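\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\ee}{\mathbf e}
\newcommand{\bfd}{\mathsf D}
\newcommand{\orb}{\Omega}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vt}{\vartheta}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title{The elliptic Macdonald identities and theta series of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an elliptic version of Macdonald's formula for $\eta^{\dim\g}$, for
every simple Lie algebra $\g$. This extends the elliptic Nekrasov--Okounkov
formula from type $A$ to all root systems. Equivalently, the genus two
analogue of the affine Weyl denominator is a holomorphic Borcherds product.
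\end{abstract}

\maketitle

\section{Introduction}

\subsection{Macdonald's formula}
Let $\g$ be a complex simple Lie algebra of rank $r$ and dimension $d$, with
Weyl group $W$, Weyl vector $\rho$ and coroot lattice $Q^\vee$. We normalize
the invariant form so that the shortest roots have square $2$, and use it to
identify the Cartan subalgebra with its dual. Let $2\kappa$ be the square of
the longest roots, and let $h^\vee$ be the dual Coxeter number. Set
$$k=\kappa h^\vee,\qquad N=k^2 .$$
The group $W\ltimes kQ^\vee$ acts simply transitively on
$$\orb=W\rho+kQ^\vee .$$
For $y=w\rho+k\gamma$ we define
$$\epsilon(y)=\det w,\qquad m(y)=\frac{|y|^2-|\rho|^2}{2k}\in\Z_{\geq0}.$$
Let $\orb^+$ be the set of dominant elements of $\orb$. For $y\in\orb^+$, let
$V_y$ be the irreducible representation of highest weight $y-\rho$. Macdonald
\cite{M} proved that
\begin{equation}\label{eta}
\sum_{y\in\orb^+}\epsilon(y)\,s^{m(y)}\dim V_y=\prod_{m\geq1}(1-s^m)^{d}.
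\end{equation}

In type $A$, interpolation in the rank turns \eqref{eta} into the hook length
formula of Nekrasov and Okounkov \cite{NO}. The latter has an elliptic
extension, in which each linear factor becomes a theta function. This is the
formula of \cite{DMVV} for the equivariant elliptic genera of the Hilbert
schemes of $\C^2$. It was conjectured by Li, Liu and Zhou \cite{LLZ} and proved
by Waelder \cite{Wa}; see also Rains and Warnaar \cite{RW}. For the other
classical types, hook length formulas were found by P\'etr\'eolle \cite{P}, and
their trigonometric versions by Wahiche \cite{Wh}. To our knowledge, no
elliptic version was known outside type $A$.

We will establish such a version for all root systems, including the
exceptional ones.

\subsection{Elliptic dimensions}
Write $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$, $q=\ee(\tau)$, $\zeta=\ee(z)$, and
$$\vt(\tau,z)=q^{1/8}(\zeta^{1/2}-\zeta^{-1/2})
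\prod_{n\geq1}(1-q^n)(1-q^n\zeta)(1-q^n\zeta^{-1}).$$
We abbreviate $\vt_a=\vt(\tau,az)$. The {\it elliptic dimension} of $V_y$ is
obtained from Weyl's dimension formula by replacing each integer $a$ with
$\vt_a$:
$$\bfd_y(\tau,z)=\prod_{\alpha>0}
\frac{\vt_{\langle\alpha,y\rangle}}{\vt_{\langle\alpha,\rho\rangle}}.$$
The elliptic dimension of the adjoint representation will be denoted
$$\psi=\sum_{n\geq0,\ l\in\Z}c(n,l)\,q^n\zeta^l .$$
For instance,
$$\psi=\frac{\vt_{h-1}\vt_{h+1}}{\vt_1^2}\ \text{ for }\mathfrak{sl}_h,
\qquad
\psi=\frac{\vt_{20}\vt_{24}\vt_{31}}{\vt_1\vt_6\vt_{10}}\ \text{ for }E_8 .$$

\subsection{The elliptic identity}
Our main result is

\begin{theorem}\label{main}
For every simple Lie algebra $\g$, we have
\begin{equation}\label{ell}
\sum_{y\in\orb^+}\epsilon(y)\,s^{m(y)}\,\bfd_y(\tau,z)
=\prod_{m\geq1,\ n\geq0,\ l\in\Z}\left(1-q^n\zeta^ls^m\right)^{c(nm,l)}.
\end{equation}
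\end{theorem}

Several specializations of \eqref{ell} are known:
\begin{itemize}
\item[(i)] for $z=0$ we recover \eqref{eta};
\item[(ii)] for $q=0$ we obtain the affine denominator formula, restricted to
the line spanned by $\rho$;
\item[(iii)] for $\g=\mathfrak{sl}_h$ we obtain the case of Waelder's formula
in which only $h$-cores contribute. Our proof of this case is independent of
\cite{Wa}.
\end{itemize}
Unlike quantum dimensions, elliptic dimensions do not define a homomorphism on
the representation ring. Thus \eqref{ell} cannot be obtained by evaluating an
identity between characters.

\subsection{Theta series of genus two}
\subsubsection{}
The Theorem can be restated symmetrically in $q$ and $s$. Put $s=\ee(N\omega)$,
and let $\left(\begin{smallmatrix}\tau&z\\ z&\omega\end{smallmatrix}\right)$
vary in the Siegel upper half space $\mathbb H_2$. Consider the theta series
$$\Delta_\g=\frac1{|W|}\sum_{x,y\in\orb}\epsilon(x)\epsilon(y)\,
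q^{|x|^2/2k}\,\zeta^{\langle x,y\rangle}\,s^{|y|^2/2k}$$
and the product
$$\Psi_\g=(qs)^{d/24}\prod_{\alpha>0}
\left(\zeta^{\langle\alpha,\rho\rangle/2}-\zeta^{-\langle\alpha,\rho\rangle/2}\right)
\prod_{\substack{n,m\geq0,\ l\in\Z\\ (n,m)\neq(0,0)}}
\left(1-q^n\zeta^ls^m\right)^{c(nm,l)}.$$

\begin{theorem}\label{siegel}
We have $\Delta_\g=\Psi_\g$. Thus the theta series $\Delta_\g$ is a holomorphic
Borcherds product of weight $r/2$, with a multiplier system, for the
paramodular group of level $N$. In particular, it vanishes only along Humbert
surfaces.
\end{theorem}

\subsubsection{}
For $\mathfrak{sl}_2$, this is the form $\Delta_{1/2}$ of Gritsenko and Nikulin
\cite{GN}. In general, the first Fourier--Jacobi coefficient of $\Delta_\g$ is
one of the theta blocks attached to root systems in \cite{GSZ}. Dittmann and
Wang \cite{DW} expressed the Borcherds products beginning with such blocks as
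additive lifts when the Lie algebra has dimension $24$. If all $r$ elliptic
variables are retained, only finitely many affine denominators admit a
hyperbolization in the sense of Sun, Wang and Williams \cite{SWW}. By contrast,
Theorem \ref{siegel} places no restriction on the dimension.

\subsection{An orthogonal Nekrasov--Okounkov formula}
Interpolation in the rank gives an identity with one more elliptic variable
$t$. Write $[u]=\vt(\tau,u)$. For an integer $a\geq1$, set
$$\bfd_a=\frac{[t+az]\,[2t-2az]}{[t-az]\,[2az]}\,
\prod_{j=1}^{a}\frac{[2t+jz]}{[jz]}\,\prod_{j=1}^{a-1}\frac{[2t-jz]}{[jz]}.$$
For a finite set $S$ of positive integers, with sum $\|S\|$, set
$$\bfd_S=\prod_{a\in S}\bfd_a\prod_{\substack{a,b\in S\\ a<b}}
\frac{[(b-a)z]^2\,[2t+(a+b)z]\,[2t-(a+b)z]}
{[(a+b)z]^2\,[2t+(b-a)z]\,[2t-(b-a)z]}.$$

\begin{theorem}\label{orth}
We have
$$\sum_S(-s)^{\|S\|}\,\bfd_S(\tau,z,t)=\exp\left(-\sum_{a,c\geq1}
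\frac{s^{ac}}{ac}\sum_{b=0}^{c-1}
\bfd_1\left(\frac{a\tau+b}{c},az,at\right)\right).$$
\end{theorem}

This is an elliptic counterpart of the formula of \cite{P}.

\subsection{Outline}
Section \ref{gen} shows that Theorems \ref{main} and \ref{siegel} are
equivalent, and that both hold once the zeros of $\Delta_\g$ are known to lie
on Humbert surfaces. In Section \ref{class} we locate these zeros for the
classical algebras, using a semihomogeneous bundle on an abelian surface. The
exceptional algebras are treated in Section \ref{exc} by an estimate for orders
of vanishing. This part includes a finite calculation, whose data we record.
Theorem \ref{orth} is derived in the last section.

\section{Generalities on Jacobi forms and Borcherds products}\label{gen}

We follow \cite{EZ} for the terminology concerning Jacobi forms.

\subsection{The denominator formula}
In our normalization,
$$\sum_{\alpha>0}\langle\alpha,u\rangle^2=k|u|^2,\qquad
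\frac{|\rho|^2}{2k}=\frac d{24},$$
and the denominator formula of \cite{M} reads
\begin{equation}\label{denom}
\sum_{x\in\orb}\epsilon(x)\,q^{|x|^2/2k}\,\ee(\langle x,u\rangle)
=\eta^r\prod_{\alpha>0}\frac{\vt(\tau,\langle\alpha,u\rangle)}{\eta}.
\end{equation}
After division by the finite Weyl denominator, it becomes the following
identity in the representation ring:
\begin{equation}\label{repring}
\sum_{y\in\orb^+}\epsilon(y)\,s^{m(y)}\,V_y=\prod_{m\geq1}\Lambda_{-s^m}(\g)
=1-\g\,s+(\Lambda^2\g-\g)\,s^2+\cdots.
\end{equation}

\begin{lemma}\label{weak}
The elliptic dimension $\bfd_y$ is a weak Jacobi form of weight $0$ and index
$m(y)N$, with integral coefficients.
\end{lemma}

{\it Proof:} The index equals $k(|y|^2-|\rho|^2)/2=m(y)N$. Since this is an
integer, and since the numerator and denominator have the same number of
factors, the multipliers cancel. The coefficient of $q^0$ is the character of
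$V_y$ at $\ee(z\rho)$, hence a Laurent polynomial in $\zeta$. Poles of $\bfd_y$
can occur only at torsion points. At a point of exact order $j$, the order of
$\bfd_y$ is
$$\#\{\alpha>0:\ j\mid\langle\alpha,y\rangle\}
-\#\{\alpha>0:\ j\mid\langle\alpha,\rho\rangle\}.$$
This is also the order of the above Laurent polynomial at a primitive $j$-th
root of unity, so it is nonnegative. Integrality follows from the product
expansion of $\vt$. \qed

\subsection{The theta series}
Let $F$ denote the left hand side of \eqref{ell}. By \eqref{repring},
$$F=1-\psi s+\cdots.$$
Summing over $x$ by means of \eqref{denom}, with $u=zy$, we find
\begin{equation}\label{fj}
\Delta_\g=\Theta\,s^{d/24}F,\qquad\text{where }
\Theta=\eta^r\prod_{\alpha>0}\frac{\vt_{\langle\alpha,\rho\rangle}}{\eta}.
\end{equation}
For a Jacobi form $f$ of weight $0$, define
$$f|V_m=\frac1m\sum_{ac=m}\sum_{b=0}^{c-1}f\left(\frac{a\tau+b}{c},az\right).$$
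The right hand side of \eqref{ell} equals $\exp(-\sum s^m\psi|V_m)$. Moreover,
$c(0,0)=r$, while $c(0,l)$ counts the roots with
$\langle\alpha,\rho\rangle=l$ when $l\neq0$. It follows that
\begin{equation}\label{fjpsi}
\Psi_\g=\Theta\,s^{d/24}\exp\Big(-\sum_{m\geq1}s^m\,\psi|V_m\Big).
\end{equation}
Therefore \eqref{ell} is equivalent to the equality $\Delta_\g=\Psi_\g$.

The series $\Delta_\g$ converges on $\mathbb H_2$. By \eqref{fj} and Lemma
\ref{weak}, $\Delta_\g^{24}$ transforms with weight $12r$ under the Jacobi
group. It is also invariant under the Fricke involution
$q\leftrightarrow s$. The group generated by these transformations contains the
paramodular group $K(N)$; see \cite{G}, \cite{IPY}. Hence $\Delta_\g^{24}$ is a
nonzero modular form for $K(N)$.

\subsection{Borcherds products}\label{borch}
By a Humbert surface we mean a rational quadratic divisor in $\mathbb H_2$.
These are countably many, and their union is the locus where the corresponding
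abelian surface has Picard number at least $2$. We will use two results.

\subsubsection{}\label{lift}
Let $f=\sum b(n,l)q^n\zeta^l$ be a weakly holomorphic Jacobi form of weight $0$
and index $N$ with integral coefficients, and let
$C=\frac14\sum_l l^2b(0,l)$. Then
$$B(f)=\eta^{b(0,0)}\prod_{l>0}\left(\frac{\vt_l}{\eta}\right)^{b(0,l)}
\ee(C\omega)\,\exp\Big(-\sum_{m\geq1}s^m f|V_m\Big)$$
extends to a meromorphic modular form of weight $b(0,0)/2$ for $K(N)$, with a
multiplier system of finite order. Its divisor is supported on Humbert
surfaces, and the multiplicities are the numbers
\begin{equation}\label{mult}
\sum_{j\geq1}b(j^2n,jl),\qquad l^2-4Nn>0.
\end{equation}
See \cite{Bo}, Theorem $2.1$ of \cite{GN}, and \cite{GPY}. By \eqref{fjpsi}, we
have $\Psi_\g=B(\psi)$.

\subsubsection{}\label{converse}
Conversely, suppose that the divisor of a nonzero modular form for $K(N)$ is
supported on Humbert surfaces. Then a positive power of the form is a constant
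multiple of some $B(f)$. This is Bruinier's converse theorem
\cite[Theorem 5.12]{Br} for the lattice $U\oplus U\oplus\langle-2N\rangle$. (By
Eichler's criterion, each $K(N)$-orbit of Humbert surfaces is a linear
combination of the Heegner divisors used there.)

\begin{lemma}\label{crit}
If $\Delta_\g$ has no zeros outside the union of the Humbert surfaces, then
$\Delta_\g=\Psi_\g$.
\end{lemma}

{\it Proof:} By Baire's theorem, every component of the divisor of $\Delta_\g$
is a Humbert surface. By \ref{converse}, $\Delta_\g^a$ is a multiple of $B(f)$
for some $a>0$ and some $f$. Dividing by the leading terms in $s$ gives
$$F^a=\exp\Big(-\sum_{m\geq1}s^mf|V_m\Big).$$
The coefficient of $s$ shows that $f=a\psi$. Taking $a$-th roots, we obtain
\eqref{ell}. \qed

\section{The classical algebras}\label{class}

Throughout this section, we fix an integer $h\geq2$ and a matrix
$$Z=\begin{pmatrix}\tau&w\\ w&\sigma\end{pmatrix}\in\mathbb H_2,$$
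and we write $s=\ee(\sigma)$. Let $A=\C^2/(\Z^2+Z\Z^2)$, and let $\mathcal L$
be the line bundle of the Riemann theta function on $A$.

\subsection{A determinant of theta functions}
For $a\in\{0,\frac12\}$ and $\nu=\pm1$, let $\mathsf V(a,\nu)$ be the
$h$-dimensional space of functions $f:a+\Z\to\C$ satisfying $f(x+h)=\nu f(x)$.
Each $u\in\C^2$ defines a bilinear form on this space:
$$\mathsf M_u(f,g)=\sum_{x,y\in a+\Z}f(x)g(y)\,
\ee\left(\frac{x^2\tau+2xyw+y^2\sigma}{2h}+xu_1+yu_2\right).$$
Given $f_1,\ldots,f_p\in\mathsf V(a,\nu)$, set $J(x)=\det(f_i(x_j))$ for
$x\in(a+\Z)^p$. The Cauchy--Binet formula gives
\begin{multline}\label{cb}
\det\mathsf M_u(f_i,f_j)=\frac1{p!}\sum_{x,y}J(x)J(y)\\
\times\ee\left(\frac{(x\cdot x)\tau+2(x\cdot y)w+(y\cdot y)\sigma}{2h}
+u_1\sum x_i+u_2\sum y_i\right).
\end{multline}
Let $\Delta_h(Z)$ denote the series $\Delta_{\mathfrak{sl}_h}$, evaluated at
$\zeta=\ee(w/h)$.

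\begin{lemma}\label{factor}
Up to a nonzero constant,
$$\det\mathsf M_u=\Delta_h(Z)\,\theta[\delta](Z,hu),$$
where $\delta$ is an even theta characteristic depending on $h,a,\nu$.
\end{lemma}

{\it Proof:} Apply \eqref{cb} to a basis. Then $J(x)\neq0$ exactly when the
coordinates of $x$ are distinct modulo $h$. Such a vector can be written
uniquely as
$$x=x^0+p\,\mathbf 1,\qquad x^0\in\orb,\quad p\in p_0+\Z.$$
Here $\mathbf 1=(1,\ldots,1)$, $p_0=a+\frac{h-1}2$, and $\orb$ refers to
$\mathfrak{sl}_h$. The function $J$ is alternating and invariant under
$hQ^\vee$. Furthermore, $\rho+\mathbf 1$ is obtained from $\rho$ by adding $h$
to one coordinate and permuting cyclically. Hence
$$J(x)=\epsilon(x^0)\,\mu^{p-p_0}J(\rho+p_0\mathbf 1),\qquad
\mu=(-1)^{h-1}\nu.$$
As $x^0$ is orthogonal to $\mathbf 1$, the sum \eqref{cb} is a nonzero multiple
of
$$\Delta_h(Z)\sum_{p,p'\in p_0+\Z}\mu^{p+p'}\,
\ee\left(\frac{p^2\tau+2pp'w+p'^2\sigma}{2}+hpu_1+hp'u_2\right).$$
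The last sum is a theta function with half-integral characteristic. It is even
because $p+p'$ is an integer. \qed

\subsection{A semihomogeneous bundle}

\begin{proposition}\label{nonzero}
If $A$ has Picard number $1$, then $\Delta_h(Z)\neq0$.
\end{proposition}

{\it Proof:} Use the basis of $\mathsf V(0,1)$ consisting of the indicator
functions of the classes modulo $h$. The entries $\mathsf M_{ij}(u)$ of the
resulting matrix form the standard basis of $H^0(A,\mathcal L^h)$. They satisfy
\begin{align*}
\mathsf M_{ij}\left(u+(1/h,0)\right)&=\ee(i/h)\,\mathsf M_{ij}(u),\\
\mathsf M_{ij}\left(u+(\tau,w)/h\right)
&=\ee(-\tau/2h-u_1)\,\mathsf M_{i+1,j}(u),\\
\mathsf M_{ij}\left(u+(0,1)\right)&=\mathsf M_{ij}(u),\\
\mathsf M_{ij}\left(u+(w,\sigma)\right)
&=\ee(-h\sigma/2-hu_2)\,\mathsf M_{ij}(u).
\end{align*}
Let $X$ be the quotient of $\C^2$ by these four translations, and let
$\pi:A\to X$ be the natural isogeny. Reading the right hand sides as operations
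on the index $i$, we obtain lifts of the translations to $\C^2\times\C^h$. The
lifts commute up to scalars. They preserve a nonzero section, so they commute.
Thus they define a vector bundle $E$ of rank $h$ on $X$, such that
\begin{equation}\label{split}
\pi^\star E=(\mathcal L^h)^{\oplus h}.
\end{equation}
The bundle $E$ is semihomogeneous in the sense of Mukai \cite{Mu}; compare
Section $2.3$ of \cite{O} for this type of descent by means of a Heisenberg
representation. The columns of the matrix are $h$ linearly independent sections
of $E$.

Set $H=c_1(E)$. By \eqref{split}, $\pi^\star H=h^2c_1(\mathcal L)$. Evaluating
on the four periods above, we see that $H$ is a polarization of type $(1,h^2)$.
In particular $H$ is primitive, so it generates the N\'eron--Severi group of
$X$.

Let $G\subset E$ be the subsheaf generated by the columns, and assume that its
rank $p$ is less than $h$. Since the columns are independent over $\C$, the
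kernel of $\mathsf M_u$ varies with the general point $u$. Its Pl\"ucker
coordinates give at least two independent sections of $\det G$. Consequently,
$c_1(G)=bH$ with $b\geq1$. On the other hand, the inclusion
$\det G\to\Lambda^pE$ and \eqref{split} give a nonzero morphism
$$\pi^\star\det G\to\mathcal L^{hp}.$$
This forces $bh^2\leq hp$, a contradiction. Thus $\det\mathsf M_u$ is not
identically zero, and Lemma \ref{factor} finishes the argument. \qed

\subsection{Proof of Theorems \ref{main} and \ref{siegel} for classical $\g$}
Take $w=kz$ and $\sigma=N\omega$. This change of variables is given by a
rational symplectic matrix, so it preserves the union of the Humbert surfaces.
By Lemma \ref{crit}, we need to show that $\Delta_\g\neq0$ whenever $A$ has
Picard number $1$. For $\mathfrak{sl}_h$, this is Proposition \ref{nonzero}.

An even theta constant of genus two vanishes only when $A$ is a product of
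elliptic curves. By Lemma \ref{factor}, the form $\mathsf M_0$ is therefore
nondegenerate on each $\mathsf V(a,\nu)$. Even and odd functions are orthogonal
for $\mathsf M_0$, so the form remains nondegenerate on either eigenspace. We
make the following choices, writing weights in the usual coordinates and letting
$\mathsf L\subset\Z^r$ denote the vectors with even sum:
$$\begin{array}{c|c|c|c|c|l}
\g&h&k&\rho&kQ^\vee&\text{eigenspace}\\ \hline
B_r&2r-1&2h&(r-\frac12,\ldots,\frac12)&h\mathsf L&
\text{odd part of }\mathsf V(\frac12,-1)\\
C_r&2r+2&h&(r,\ldots,1)&h\Z^r&\text{odd part of }\mathsf V(0,1)\\
D_r&2r-2&h&(r-1,\ldots,0)&h\mathsf L&\text{even part of }\mathsf V(0,1)
\end{array}$$
In each case $\langle x,y\rangle=\frac kh\,x\cdot y$, and evaluation at the
coordinates of $\rho$ identifies the eigenspace with $\C^r$.

Form $J$ from a basis of the eigenspace. Its support is the orbit of $\rho$
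under signed permutations and translations by $h\Z^r$. This orbit equals
$\orb$. Indeed, $\rho$ is fixed by $x_1\mapsto h-x_1$ in types $B$ and $D$, and
also by $x_r\mapsto-x_r$ in type $D$. Moreover, $J$ is $W$-alternating and
$kQ^\vee$-periodic, so that $J=J(\rho)\,\epsilon$ on $\orb$. By \eqref{cb}, the
determinant of $\mathsf M_0$ on the eigenspace is a nonzero multiple of
$\Delta_\g$. Hence $\Delta_\g\neq0$. \qed

\begin{remark}
Together with Lemma \ref{factor}, Theorem \ref{siegel} evaluates the $h\times h$
determinant of the level $h$ theta functions of an abelian surface as a single
theta function times an explicit infinite product. This may be viewed as a
genus two counterpart of the elliptic determinant of Frobenius.
\end{remark}

\section{The exceptional algebras}\label{exc}

The argument has three steps. We verify \eqref{ell} modulo $s^3$, we show that
$\Psi_\g$ is holomorphic, and we prove that $\Delta_\g-\Psi_\g$ vanishes to an
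order too high for its weight.

For the five exceptional algebras, cancellation in Weyl's formula leaves
\begin{equation}\label{vogel}
\psi=-\prod_{i=1}^3\frac{\vt_{k-v_i}}{\vt_{v_i}},\qquad v_1+v_2+v_3=\frac k2,
\end{equation}
with the following values:
$$\begin{array}{c|ccccc}
\g&G_2&F_4&E_6&E_7&E_8\\ \hline
k&12&18&12&18&30\\
v&(-3,4,5)&(-2,5,6)&(-1,3,4)&(-1,4,6)&(-1,6,10)
\end{array}$$
The $v_i$ are Vogel's parameters, up to scale. At $q=0$, \eqref{vogel} is the
universal formula for the quantum dimension of $\g$, see \cite{MV}. The general
case follows from this one. Indeed, the functions $\zeta^{a/2}-\zeta^{-a/2}$,
$a>0$, are multiplicatively independent, so that
\begin{equation}\label{unique}
\text{a product }\pm\prod_{a>0}\vt_a^{e_a}
\text{ is determined by its leading term in }q.
\end{equation}

\subsection{The second coefficient}\label{second}
For independent variables $x_1,x_2,x_3$ with sum $t$, define
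$$P(\tau,x)=-\prod_{i=1}^3\frac{[2t-x_i]}{[x_i]},\qquad
P_2(\tau,x)=\prod_{i=1}^3
\frac{[2t-x_i]\,[t+x_i]\,[2t-2x_i]}{[x_i]\,[2x_i]\,[t-x_i]}.$$

\begin{lemma}\label{two}
We have
$$P(\tau,x)^2-P(2\tau,2x)-P\left(\tfrac\tau2,x\right)
-P\left(\tfrac{\tau+1}2,x\right)=2P_2(\tau,x).$$
\end{lemma}

The case $q=0$ is the known universal formula for the quantum dimension of
$\Lambda^2\g-\g$; see \cite{AM}.

\vskip.1in
{\it Proof:} Let $T$ be the difference of the two sides. It transforms as a
meromorphic Jacobi form of weight $0$ whose index is the quadratic form $8t^2$.
Fix general $t$ and $x_3$, and eliminate $x_2=t-x_3-x_1$. Then $T$ and $P$ are
elliptic functions of $x_1$. The poles of $T$ can occur only where $x_1$ or
$x_2$ is a $2$-torsion point.

Near $x_1=\frac12$, only the terms $P(2\tau,2x)$ and $P_2$ are singular. Write
$x_1=\frac12+\xi$ and $b=t-\frac12$. Since $\vt(2\tau,2u)$ is a constant
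multiple of $[u][u+\frac12]$, we find as $\xi\to0$ that
$$P(2\tau,2x)\sim-\frac{K}{[\xi]},\qquad P_2\sim\frac K{[2\xi]},$$
where
$$K=\frac{[2b]\,[2b+\frac12]}{[\frac12]}\prod_{j=2,3}
\frac{[2b-x_j]\,[2b-x_j+\frac12]}{[x_j]\,[x_j+\frac12]}.$$
The two simple poles cancel in $T$. By $SL_2(\Z)$-covariance, $T$ is regular at
all nonzero $2$-torsion values of $x_1$. As $x_1\to0$, both $P^2$ and $2P_2$
are asymptotic to
$$\left(\frac{[2t]\,[2t-x_2]\,[2t-x_3]}{[x_1]\,[x_2]\,[x_3]}\right)^2,$$
so $T$ has at most a simple pole there. Finally, every term of $T$ vanishes at
$x_1=2t$. The same statements hold for $x_2$.

It follows that $T/P$ has no poles, hence is independent of $x_1$. By symmetry
in the three variables, $T/P$ depends only on $\tau$ and $t$. Now take
$x=(-z,z,z)$, so that $t=z$, $P=\vt_3/\vt_1$ and $P_2=0$. Then $T/2$ is the
coefficient of $s^2$ on the right of \eqref{ell} for $\mathfrak{sl}_2$. This
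coefficient vanishes by Section \ref{class}, because for $\mathfrak{sl}_2$ the
integers $m(y)$ are $0,1,3,\ldots$. Thus $T=0$. \qed

\vskip.1in
Let $\g$ be exceptional. By \eqref{vogel} and the Lemma, the coefficient of
$s^2$ on the right of \eqref{ell} is
$$\tfrac12\psi^2-\psi|V_2=P_2(\tau,zv).$$
Its value at $q=0$ is the character of $\Lambda^2\g-\g$ at $\ee(z\rho)$. This
representation is irreducible, of dimension $77$, $1274$, $2925$, $8645$ or
$30380$. By \eqref{repring}, there is a single $y\in\orb^+$ with $m(y)=2$, and
it satisfies $\epsilon(y)=1$ and $V_y=\Lambda^2\g-\g$. Now \eqref{unique} gives
$\bfd_y=P_2(\tau,zv)$. Therefore \eqref{ell} holds modulo $s^3$.

\subsection{Holomorphy of the product}

\begin{proposition}\label{hol}
For exceptional $\g$, the Borcherds product $\Psi_\g$ is holomorphic.
\end{proposition}

We must show that the sums \eqref{mult} formed from $\psi$ are nonnegative.
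Call $(n,l)$ {\it polar} if $D=l^2-4Nn>0$. The coefficient $c(n,l)$ depends
only on $D$ and on $\pm l$ modulo $2N$. We call two pairs equivalent when these
invariants agree. It suffices to find the polar coefficients with
$0\leq l\leq N$. Those with $n=0$ count roots, so they are nonnegative.

\subsubsection{The Newton polygon}
Write $\psi=\prod\vt_a^{e_a}$ with $a>0$. For $x>0$, assign to $q^n\zeta^l$ the
weight $n-lx$. For general $x$, the product expansion of $\vt$ shows that
\begin{equation}\label{vertex}
\psi=\pm q^{n_x}\zeta^{l_x}\prod_a\prod_{j\in\Z}(1-Y_{a,j})^{e_a},
\end{equation}
where $Y_{a,j}$ is the one of $(q^j\zeta^a)^{\pm1}$ which has positive weight.
The points $(n_x,l_x)$ are vertices of the Newton polygon of $\psi$. For small
$x$ the sign is positive, and the vertex is $(0,\frac12\sum ae_a)$. At a reduced
fraction $x=p/b$, the part of $\psi$ of lowest weight is the preceding vertex
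monomial multiplied by the polynomial
\begin{equation}\label{edge}
\prod_{b\mid a}\left(1-X^{a/b}\right)^{e_a},\qquad X=q^p\zeta^b.
\end{equation}
This gives the next vertex, as well as all coefficients along the edge. Letting
$x$ increase from $0$ to $\frac12$, we obtain the following vertices, with their
signs.

{\raggedright
\begin{itemize}
\item[$G_2$:] $(0,9)^+$, $(1,24)^-$, $(2,32)^+$, $(4,47)^-$, $(5,54)^+$,
$(7,64)^+$, $(8,68)^+$, $(12,83)^-$, $(14,90)^+$, $(18,102)^+$, $(21,110)^-$,
$(25,120)^-$, $(28,127)^+$, $(35,142)^-$.

\item[$F_4$:] $(0,16)^+$, $(1,36)^-$, $(2,49)^+$, $(3,61)^-$, $(5,81)^+$,
$(8,101)^-$, $(10,114)^+$, $(11,120)^+$, $(14,135)^+$, $(17,148)^-$,
$(25,180)^-$, $(31,200)^+$, $(35,213)^-$, $(37,219)^-$, $(44,239)^+$,
$(49,252)^-$, $(55,267)^-$, $(60,279)^+$, $(69,299)^-$, $(75,312)^+$.

\item[$E_6$:] $(0,11)^+$, $(1,24)^-$, $(2,33)^+$, $(3,41)^-$, $(5,54)^+$,
$(7,63)^-$, $(10,76)^+$, $(11,80)^+$, $(15,93)^-$, $(17,99)^-$, $(20,107)^+$,
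$(25,120)^-$, $(29,129)^+$, $(35,142)^-$.

\item[$E_7$:] $(0,17)^+$, $(1,36)^-$, $(2,50)^+$, $(3,62)^-$, $(5,81)^+$,
$(7,95)^-$, $(10,114)^+$, $(11,120)^+$, $(15,139)^-$, $(18,153)^+$,
$(20,161)^+$, $(25,180)^-$, $(29,194)^+$, $(35,213)^-$, $(37,219)^-$,
$(42,233)^+$, $(49,252)^-$, $(54,264)^+$, $(62,283)^-$, $(68,297)^+$,
$(77,316)^-$.

\item[$E_8$:] $(0,29)^+$, $(1,60)^-$, $(2,84)^+$, $(3,104)^-$, $(5,135)^+$,
$(7,159)^-$, $(10,190)^+$, $(11,200)^+$, $(14,224)^-$, $(18,255)^+$,
$(21,275)^-$, $(26,306)^+$, $(29,324)^+$, $(35,355)^-$, $(37,365)^-$,
$(42,389)^+$, $(49,420)^-$, $(60,464)^-$, $(68,495)^+$, $(77,526)^-$,
$(84,550)^+$, $(87,560)^+$, $(97,591)^-$, $(103,609)^-$, $(110,629)^+$,
$(121,660)^-$, $(130,684)^+$, $(142,715)^-$, $(146,725)^-$, $(156,749)^+$,
$(169,780)^-$, $(178,800)^+$, $(192,831)^-$, $(203,855)^+$, $(218,886)^-$.
\end{itemize}
\par}

\noindent In each case, the edge for $x=\frac12$ starts at the last vertex
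listed and has midpoint $(N/4,N)$.

\subsubsection{Interior points}
The function $D$ is convex along each edge. If the edge corresponds to $p/b$,
then at an interior lattice point $D$ is smaller by at least $4N/b$ than at the
point of the edge with the same $l$. Hence polar interior points can occur only
next to edges having an endpoint with $D>4N/b$. Comparing these edges with the
curve $l=2k\sqrt n$, we find no such points in the first four cases. For $E_8$
there are four:
$$(11,199),\quad(30,329),\quad(88,563),\quad(204,857).$$
Apply \eqref{vertex} with $x$ slightly larger than $\frac1{10}$, $\frac16$,
$\frac3{10}$, $\frac{11}{24}$ respectively. We need the coefficients of
$\zeta^{-1}$, $q\zeta^5$, $q\zeta^3$, $q\zeta^2$ in the product. In each case,
every $Y_{a,j}$ containing a positive power of $q$ has larger weight than the
required monomial. The four coefficients of $\psi$ are therefore $1,0,0,0$.

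\subsubsection{The negative coefficients}
All negative polar coefficients thus lie on the boundary, where they are given
by \eqref{edge}. Each of them equals $-1$. The table lists them, together with
an integer $j$ and a pair equivalent to $(j^2n,jl)$.
$$\begin{array}{c|l|c|l}
\g&(n,l)&j&\text{class of }(j^2n,jl)\\ \hline
G_2&(21,110),\ (35,142)&2&(8,68),\ (0,4)\\ \hline
F_4&(55,267)&2&(10,114)\\
&(35,213),\ (37,219)&3&\text{both }(0,9)\\ \hline
E_6&(35,142)&2&(0,4)\\
&(15,93),\ (17,99)&3&\text{both }(0,9)\\ \hline
E_7&(77,316),\ (79,320),\ (80,322)&2&(0,16),\ (0,8),\ (0,4)\\
&(35,213),\ (37,219)&3&\text{both }(0,9)\\ \hline
E_8&(7,159),\ (21,275)&2&(28,318),\ (84,550)\\
&(218,886),\ (221,892)&2&(0,28),\ (0,16)\\
&(223,896),\ (224,898)&2&(0,8),\ (0,4)\\
&(3,104)&3&(27,312)\\
&(97,591),\ (103,609)&3&\text{both }(0,27)\\
&(99,597),\ (101,603)&3&\text{both }(0,9)\\
&(35,355),\ (37,365)&5&\text{both }(0,25)\\
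&(142,715),\ (146,725)&5&\text{both }(0,25)
\end{array}$$
Every pair in the last column has a positive coefficient. Hence each negative
term of a sum \eqref{mult} is matched with a positive term of the same sum. The
matching is injective. Indeed, pairs with the same partner in the table have the
same $D$, whereas the terms of \eqref{mult} have distinct values of $D$. All the
sums are therefore nonnegative, and Proposition \ref{hol} follows. \qed

\subsection{Orders of vanishing}
\subsubsection{}
For a nonzero Jacobi form $\phi=\sum b(n,l)q^n\zeta^l$ of index $I$, possibly
weak or with a multiplier, we use the order function of \cite{GSZ}:
$$\ord(\phi,x)=\min\{n+lx+Ix^2:\ b(n,l)\neq0\}.$$
It is continuous, has period $1$, and is additive on products. We have
\begin{equation}\label{ordtheta}
\ord(\vt_a,x)=\tfrac12\operatorname{dist}\left(ax,\tfrac12+\Z\right)^2.
\end{equation}

\begin{lemma}\label{valence}
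Let $\phi\neq0$ be a holomorphic Jacobi form of weight $\varpi$ and index
$I>0$, with a multiplier of finite order. Assume that
$\ord(\phi,x_i)\geq a_i\geq0$, and that the intervals with centers $x_i$ and
radii $\sqrt{a_i/I}$ embed disjointly in $\mathbb R/\Z$. Then
$$\frac2{3\sqrt I}\sum_ia_i^{3/2}\leq\int_0^1\ord(\phi,x)\,dx
\leq\frac\varpi{12}.$$
\end{lemma}

{\it Proof:} The Fourier support satisfies $l^2\leq4nI$, so each function
$\sqrt{n+lx+Ix^2}$ is Lipschitz with constant $\sqrt I$. The same is true of
their minimum. On the $i$-th interval we obtain
$$\ord(\phi,x)\geq\left(\sqrt{a_i}-\sqrt I\,|x-x_i|\right)^2,$$
and the order is nonnegative elsewhere. Integration gives the first inequality.

For the second, we pass to a power and assume that the multiplier is trivial.
Let $p$ be a large prime. For $0\leq a,b<p$, not both zero, set
$$f_{a,b}(\tau)=q^{Ia^2/p^2}\,\phi\left(\tau,\frac{a\tau+b}p\right).$$
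Acting in weight $\varpi$, the group $SL_2(\Z)$ permutes these functions
transitively, up to roots of unity; cf.\ Theorem $1.3$ of \cite{EZ}. None of
them is zero, because for general $\tau$ the form $\phi$ has only $2I$ zeros on
the elliptic curve. A power of their product is a modular form of level one.
The valence formula implies
$$\sum_{a,b}\ord\left(\phi,\frac ap\right)\leq\sum_{a,b}\ord_qf_{a,b}
\leq(p^2-1)\frac\varpi{12}.$$
It remains to divide by $p^2$ and let $p\to\infty$. \qed

\subsubsection{Proof of Theorems \ref{main} and \ref{siegel} for exceptional
$\g$}
Assume that $\Delta_\g\neq\Psi_\g$. As in Aoki's method \cite{A}, we combine
the symmetry in $q$ and $s$ with a bound for the first nonzero Fourier--Jacobi
coefficient. By \eqref{fj}, \eqref{fjpsi} and Subsection \ref{second}, the
leading term of $\Delta_\g-\Psi_\g$ is
$$\phi\,s^M,\qquad\phi=\Theta\chi,\quad M=m+\frac d{24},\quad m\geq3.$$
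Here $\chi$ is the difference of the coefficients of $s^m$ in \eqref{ell}. By
Proposition \ref{hol} and the Koecher principle, $\phi$ is a holomorphic Jacobi
form, of weight $r/2$ and index $Mk^2$. Since $\Delta_\g-\Psi_\g$ is symmetric
in $q$ and $s$, we have
$$\ord(\phi,0)\geq M.$$
Lemma \ref{valence}, applied to the single point $0$, yields
$$m\leq\frac{rk}{16}-\frac d{24}.$$
For $G_2,F_4,E_6,E_7$, the right hand side equals $\frac{11}{12}$, $\frac73$,
$\frac54$, $\frac73$. This contradicts $m\geq3$.

For $E_8$ more points are needed. We claim that
\begin{equation}\label{torsion}
\ord(\chi,x)\geq0\quad\text{for }x\in\tfrac1k\Z.
\end{equation}
For $y\in\orb^+$, the integers $\langle\alpha,y\rangle$ agree modulo $k$ with
the integers $\langle\alpha,\rho\rangle$, up to signs and ordering. Thus
\eqref{ordtheta} gives $\ord(\bfd_y,x)=0$ at these points. This applies in
particular to $\psi$. Consequently, each factor $1-q^n\zeta^ls^j$ which occurs
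on the right of \eqref{ell} satisfies
$$j\,(n+lx+jNx^2)=nj+l(jx)+N(jx)^2\geq\ord(\psi,jx)=0.$$
Both sides of \eqref{ell} therefore have coefficients of nonnegative order at
$x$, which proves \eqref{torsion}.

Among the $120$ positive roots of $E_8$, the height is divisible by $2$, $3$,
$5$ for $56$, $36$, $20$ roots respectively. The heights $\pm1$ and $\pm2$
modulo $5$ occur $50$ times each. These counts follow from the fact that the
number of roots of height $j\geq1$ is the number of exponents
$1,7,11,13,17,19,23,29$ which are at least $j$. Using \eqref{ordtheta} in
$\Theta=\eta^{-112}\prod\vt_{\langle\alpha,\rho\rangle}$, we compute
$$\ord\left(\Theta,\tfrac12\right)=\tfrac73,\qquad
\ord\left(\Theta,\tfrac a3\right)=1,\qquad
\ord\left(\Theta,\tfrac b5\right)=\tfrac13,$$
for $a=1,2$ and $b=1,2,3,4$. By \eqref{torsion}, these are lower bounds for the
order of $\phi$.

We apply Lemma \ref{valence} to these seven points and to $0$. The intervals
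are disjoint: the centers are at least $\frac1{15}$ apart, the radius at $0$ is
$\frac1{30}$, and the other radii are less than $\frac1{60}$. The result is
$$M+\frac{(7/3)^{3/2}+2+4\cdot3^{-3/2}}{\sqrt M}\leq15.$$
The numerator exceeds $6.2$, while $M\geq3+\frac{31}3=\frac{40}3$. The function
$M+6.2/\sqrt M$ increases in this range, and at $M=\frac{40}3$ it exceeds
$\frac{40}3+\frac{6.2}{3.7}>15$. This contradiction settles the last case. \qed

\section{The orthogonal Nekrasov--Okounkov formula}

We deduce Theorem \ref{orth} from Theorem \ref{main} in type $D_{K+1}$. Here
$k=2K$, and the coordinates of $\rho$ are $\rho_b=K-b$ for $0\leq b\leq K$. Fix
$m\geq1$, and let $K$ be large compared to $m$.

By the description of $\orb$ in Section \ref{class}, the absolute values of the
coordinates of $y\in\orb$ can be ordered so that $y_b\equiv\pm\rho_b$ modulo
$k$. The choices $y_b=K-b$ and $y_b=K+b$ contribute $0$ and $b$ to $m(y)$. Any
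other choice contributes at least $K$. Hence the elements $y\in\orb^+$ with
$m(y)=m$ correspond to the sets
$$S=\{b>0:\ y_b=K+b\},\qquad\|S\|=m.$$
Sorting the $y_b$ in decreasing order takes $\|S\|$ adjacent transpositions, so
that $\epsilon(y)=(-1)^m$.

When $S=\{a\}$, Weyl's product is
$$\bfd_y=\prod_{\substack{0\leq b\leq K\\ b\neq a}}
\frac{\vt_{a+b}\,\vt_{k+a-b}}{\vt_{|a-b|}\,\vt_{k-a-b}}
=\frac{\vt_{K+a}\,\vt_{k-2a}}{\vt_{K-a}\,\vt_{2a}}
\prod_{j=1}^a\frac{\vt_{k+j}}{\vt_j}\prod_{j=1}^{a-1}\frac{\vt_{k-j}}{\vt_j}.$$
This is $\bfd_a$ at $t=Kz$. For general $S$, a pair $a<b$ in $S$ contributes
$$\frac{\vt_{k+a+b}}{\vt_{k-a-b}}\ \text{ to }\bfd_y,\qquad
\frac{\vt_{a+b}^2\,\vt_{k+a-b}\,\vt_{k-a+b}}{\vt_{b-a}^2\,\vt_{k-a-b}^2}
\ \text{ to }\prod_{a\in S}\bfd_a.$$
All other pairs of indices contribute equally to both. The quotient of the two
expressions is the factor in the definition of $\bfd_S$. Thus
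$\bfd_y=\bfd_S(\tau,z,Kz)$, and in particular $\psi=\bfd_1(\tau,z,Kz)$.

By Theorem \ref{main}, the coefficients of $s^m$ on the two sides of Theorem
\ref{orth} agree at $t=Kz$ for all large $K$. Expanded in $q$, they have
coefficients which are rational functions of $\ee(t/2)$ and $\ee(z/2)$.
Agreement for infinitely many $K$ forces these rational functions to coincide.
\qed

\end{document}
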